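\documentclass[11pt,english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}
\usepackage{babel}

\newcommand{\noun}[1]{\textsc{#1}}
\newcommand{\E}{\mathbb{E}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{An almost fixed point theorem and a gap in the growth of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A finitely generated group that is not virtually nilpotent is shown to have at least $\exp(c(\log n)^{4/3})$ elements in every ball of radius $n$, where $c>0$ is an absolute constant. Equivalently, one ball of radius $R\geq\exp(CD^{3})$ with at most $R^{D}$ elements forces the group to be virtually nilpotent. This removes one of the two exponentials from the finitary version of Gromov's theorem due to Shalom and Tao. The main tool is an almost fixed point theorem for isometric actions on Hilbert spaces: a group with one small ball leaves almost invariant a sphere of metric functionals whose dimension is linear in $D$. There are consequences for homomorphisms to the integers and for random walks. The bound $\exp(c\sqrt{n})$ conjectured by Grigorchuk is not reached.
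\end{abstract}

\section{Introduction}

Gromov proved in 1981 that groups of polynomial growth are virtually nilpotent \cite{Gr81}. Soon afterwards Grigorchuk found groups whose growth is neither polynomial nor exponential \cite{Gri84}. Since then it has been asked how slowly a group can grow without being virtually nilpotent. Grigorchuk's gap conjecture places the threshold at $\exp(\sqrt{n})$, see \cite{Gri14}. This is known for residually nilpotent groups \cite{Gri89,LM91} and, with a smaller power of $n$, for residually solvable groups \cite{Wi11}. For arbitrary groups the strongest lower bound known to us is
\[
n^{c(\log\log n)^{c}},
\]
which Shalom and Tao \cite{ST10} obtained in 2010 by making Kleiner's proof \cite{Kl10} of Gromov's theorem effective.

Fixed points at infinity give one approach to such statements. Karlsson \cite{K24} showed that an isometry of a space with a conical bicombing fixes a metric functional, and that for Hilbert spaces this contains the mean ergodic theorem. He also noted that a group fixing a metric functional acquires a homomorphism to $\mathbb{R}$. Finding such a homomorphism on a subgroup of finite index is the central step in most proofs of Gromov's theorem, and finite orbits of metric functionals were proposed as a way to do this in \cite{K08}, see also \cite{TY16}. The purpose of this paper is to prove a quantitative fixed point theorem of this kind for groups, and to deduce from it a much wider gap.

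All generating sets below are finite, symmetric and contain the identity $e$. For a generating set $S$ we write $|g|_{S}$ for the word length and $B_{S}(r)=\{g:|g|_{S}\leq r\}$, where $r$ is any nonnegative real number.

\begin{thm}\label{thm:gap}
There is an absolute constant $C$ with the following property. Let $G$ be a group with generating set $S$, and let $D\geq1$. If
\[
|B_{S}(R)|\leq R^{D}\qquad\text{for some }R\geq\exp(CD^{3}),
\]
then $G$ is virtually nilpotent. Consequently, with $c=C^{-1/3}$, every finitely generated group that is not virtually nilpotent satisfies
\[
|B_{S}(r)|\geq\exp\left(c(\log r)^{4/3}\right)
\]
for every generating set $S$ and every $r\geq1$.
\end{thm}

The first assertion was proved in \cite{ST10} for $R\geq\exp(\exp(CD^{C}))$. That paper also has a version with index bounds that is meaningful for finite groups, which we do not pursue. As in \cite{ST10}, our constant $C$ is effective.

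\paragraph*{\noun{Metric functionals}}

The \emph{metric functionals} of a metric space with base point $x_{0}$ are the pointwise limits of the functions $d(\cdot,y)-d(x_{0},y)$. In a real Hilbert space each unit vector $u$ gives one, namely $h_{u}(x)=-(x,u)$. An isometric action of a group $\Gamma$ has the form
\[
gx=\pi(g)x+b(g),
\]
where $\pi$ is an orthogonal representation and $b(gh)=b(g)+\pi(g)b(h)$. On these functionals it is given by $gh_{u}=h_{\pi(g)u}$. Unlike a single isometry, a group need not fix any metric functional, as the infinite dihedral group acting on the line shows. We therefore look for an invariant sphere of functionals of small dimension.

Given a generating set $S$, let $\mu$ be the average of the point mass at $e$ and the uniform measure on $S$. Given also $R$, put $L=\log R$ and $\zeta=\sum_{s}\mu(s)b(s)$. We call the action \emph{balanced} if
\[
\sum_{s}\mu(s)\left\Vert b(s)\right\Vert ^{2}=1\qquad\text{and}\qquad\left\Vert \zeta\right\Vert \leq LR^{-1/4}.
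\]
Moving the origin to $\zeta/2$ lowers the first sum by at least $\left\Vert \zeta\right\Vert ^{2}$. Hence every action with positive minimal displacement becomes balanced after a change of origin and scale.

\begin{thm}\label{thm:fix}
Let $D\geq1$ and $L=\log R\geq CD^{3}$, with $C$ a large absolute constant. Let $\Gamma$ have a generating set $S$ with $|S|\leq L^{2}$ and $|B_{S}(R^{1/2})|\leq R^{D}$. Then for every balanced action of $\Gamma$ on a real Hilbert space there is an orthogonal projection $Q$ of rank at most $4000D$ such that
\[
\left\Vert \pi(s)Q-Q\pi(s)\right\Vert \leq R^{-1/13}\quad\text{for all }s\in S,\qquad\text{and}\qquad\sum_{s}\mu(s)\left\Vert Qb(s)\right\Vert ^{2}\geq\frac{3}{4}.
\]
\end{thm}

Thus the functionals $h_{u}$ with $u$ in the range of $Q$ form an almost invariant sphere, and they detect most of the displacement.

For groups of polynomial growth, an exactly invariant finite dimensional subspace was found by Ozawa \cite{Oz18} through a limiting argument, see also \cite{EO18}. We use his ergodic averages of $b\otimes b$, together with an entropy inequality going back to Erschler and Karlsson \cite{EK10} and to Benjamini, Duminil-Copin, Kozma and Yadin \cite{BDKY15}. What is new in Theorem \ref{thm:fix} is that the rank is linear in $D$ while the error is a negative power of $R$. The corresponding dimension bound in \cite{ST10} is exponential in a power of $D$.

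The passage from Theorem \ref{thm:fix} to Theorem \ref{thm:gap} uses three classical devices that also appear in \cite{ST10}: the box principle in a compact group, the shrinking of commutators near the identity, and Milnor's argument for finite generation \cite{Mi68}. They produce a subgroup with smaller balls, and the step is repeated about $D$ times. The second new point is that all these steps can be performed at one and the same scale. If each step replaced $R$ by a fixed power of $R$, the double exponential would return.

\paragraph*{\noun{Homomorphisms to the integers}}

In the end the almost invariant functionals can be traded for a true homomorphism, on a subgroup of controlled index:

\begin{cor}\label{cor:hom}
Let $G$ be infinite, and suppose that $|B_{S}(R)|\leq R^{D}$ for some $D\geq1$ and $R\geq\exp(CD^{3})$. Then $G$ has a subgroup of index at most $3^{4D^{2}}$ that maps onto $\mathbb{Z}$.
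\end{cor}

\paragraph*{\noun{Random walks}}

A lower bound on growth gives an upper bound on return probabilities, by an argument of Coulhon and Saloff-Coste \cite{CS93}. So the gap is also visible in the random walk:

\begin{cor}\label{cor:walk}
If $G$ is not virtually nilpotent, then for all $n\geq1$
\[
\mu^{*2n}(e)\leq4\exp\left(-\frac{c}{7}(\log n)^{4/3}\right)+\exp\left(-\frac{\sqrt{n}}{16|S|}\right).
\]
\end{cor}

\section{Preliminaries}\label{sec:prelim}

From now on $D\geq1$ and $L=\log R\geq CD^{3}$, where $C$ is large. In particular $D\leq L^{1/3}$. Hence any fixed power of $L$, and any fixed power of $\exp(D^{2})$, is smaller than any fixed positive power of $R$. We use this finitely many times, mostly without comment. We write
\[
\epsilon=R^{-1/13}.
\]

Let $\Gamma$ have a generating set $S$ with $|S|\leq L^{2}$, so that $\mu(s)\geq1/(2L^{2})$ for $s\in S$. Let $s_{1},s_{2},\ldots$ be independent with law $\mu$, let $w_{n}=s_{1}\cdots s_{n}$, and let $H(n)$ be the entropy of $w_{n}$. For $s\in S$ let $p_{s}$ be the law of $sw_{n}$, let $q=\sum_{s}\mu(s)p_{s}$ be the law of $w_{n+1}$, and put
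\[
\kappa_{n}(s)=\sum_{g}p_{s}(g)\log\frac{p_{s}(g)}{q(g)}\geq0.
\]
Each $p_{s}$ has entropy $H(n)$, and so
\begin{equation}\label{eq:entropy}
\sum_{s}\mu(s)\kappa_{n}(s)=H(n+1)-H(n).
\end{equation}
The next inequality is taken from \cite{BDKY15}, compare \cite{EK10}.

\begin{lem}\label{lem:entropy}
For every $f:\Gamma\rightarrow\mathbb{R}$ and $s\in S$,
\[
\left|\E f(sw_{n})-\E f(w_{n+1})\right|^{2}\leq2\kappa_{n}(s)\left(\E f(sw_{n})^{2}+\E f(w_{n+1})^{2}\right).
\]
\end{lem}

\begin{proof}
Write $p_{s}-q=(\sqrt{p_{s}}-\sqrt{q})(\sqrt{p_{s}}+\sqrt{q})$ and apply the Cauchy--Schwarz inequality. We have $(\sqrt{p_{s}}+\sqrt{q})^{2}\leq2(p_{s}+q)$. Also $\sum(\sqrt{p_{s}}-\sqrt{q})^{2}\leq\kappa_{n}(s)$, by the inequality $-\log x\geq1-x$ at $x=\sqrt{q/p_{s}}$.
\end{proof}

Consider a balanced action of $\Gamma$. Then $\left\Vert b(s)\right\Vert ^{2}\leq2L^{2}$ for $s\in S$, and hence
\begin{equation}\label{eq:lip}
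\left\Vert b(g)\right\Vert \leq2L|g|_{S}.
\end{equation}
Put $b_{0}(s)=b(s)-\zeta$. This has mean zero, and $\sum_{s}\mu(s)\left\Vert b_{0}(s)\right\Vert ^{2}\leq1$. By the cocycle identity, the martingale
\begin{equation}\label{eq:mart}
Y_{n}=\sum_{j=1}^{n}\pi(w_{j-1})b_{0}(s_{j})\qquad\text{satisfies}\qquad\left\Vert b(w_{n})-Y_{n}\right\Vert \leq n\left\Vert \zeta\right\Vert .
\end{equation}

Balanced actions exist, by a finitary form of the construction of harmonic cocycles of Mok \cite{Mo95} and Korevaar and Schoen \cite{KS97}. Similar arguments occur in \cite{ST10,LP13}.

\begin{lem}\label{lem:exist}
If $\Gamma$ is infinite, $|S|\leq L^{2}$ and $|B_{S}(R^{1/2})|\leq R^{D}$, then $\Gamma$ has a balanced action.
\end{lem}

\begin{proof}
Let $\pi$ be the left regular representation on $\ell^{2}(\Gamma)$ and let $P=\sum_{s}\mu(s)\pi(s)$. Since $\mu$ is symmetric and $\mu(e)\geq1/2$, we have $0\leq P\leq1$. Put $\xi_{n}=P^{n}\delta_{e}=\mu^{*n}$ and
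\[
a_{n}=((1-P)\xi_{n},\xi_{n})=\frac{1}{2}\sum_{s}\mu(s)\left\Vert \pi(s)\xi_{n}-\xi_{n}\right\Vert ^{2}.
\]
The sequence $a_{n}$ is nonincreasing and $a_{0}\leq1$.

Let $N=\lfloor R^{1/2}\rfloor$. The function $\xi_{N}$ is at least $R^{-D}$ at some point of $B_{S}(N)$. It vanishes at every point of length $N+1$, and such points exist because $\Gamma$ is infinite. So along a path with at most $2N+1$ edges there is an edge across which $\xi_{N}$ changes by at least $R^{-D}/(2N+1)$. This gives
\[
a_{N}\geq\frac{R^{-2D}}{4L^{2}(2N+1)^{2}}\geq R^{-4D}.
\]
Hence for some $n<N$ we have $a_{n+1}\geq a_{n}\exp(-4DL/N)\geq a_{n}(1-L^{2}R^{-1/2})$. Since $1-P\leq1-P^{2}$,
\[
\left\Vert (1-P)\xi_{n}\right\Vert ^{2}\leq((1-P)(1-P^{2})\xi_{n},\xi_{n})=a_{n}-a_{n+1}\leq L^{2}R^{-1/2}a_{n}.
\]
The cocycle $b(g)=(\pi(g)\xi_{n}-\xi_{n})/\sqrt{2a_{n}}$ therefore defines a balanced action.
\end{proof}

Now let $G$ be a group as in the first part of Theorem \ref{thm:gap}. We write $B(r)$ for the balls of $G$ in its given generating set, and keep the letter $S$ for generating sets of subgroups. Put $M=\lfloor L^{3/2}\rfloor$, so that
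\begin{equation}\label{eq:M}
|B(R)|\leq R^{D}<2^{M}.
\end{equation}
Our convention for commutators is $[g,h]=g^{-1}h^{-1}gh$. The following is Milnor's argument \cite{Mi68}, compare \cite{ST10}.

\begin{lem}\label{lem:milnor}
\emph{(a)} If $X\subseteq B(R^{3/4})$ is symmetric and contains $e$, then the subgroup $\langle X\rangle$ has a generating set contained in $X$ with at most $L^{2}$ elements.

\emph{(b)} If a subgroup $\Delta$ has a generating set $\Sigma\subseteq B(R^{1/2})$, then $[\Delta,\Delta]$ has a generating set with at most $L^{2}$ elements, all of the form
\[
x[s,t]x^{-1}\qquad\text{with }s,t\in\Sigma,\quad x\in\Delta,\quad|x|_{\Sigma}<M.
\]
\end{lem}

\begin{proof}
There is no sequence $y_{1},\ldots,y_{M}$ in $B(R^{3/4})$ with $y_{i}\notin\langle y_{1},\ldots,y_{i-1}\rangle$ for all $i$. Indeed, the $2^{M}$ products $y_{1}^{e_{1}}\cdots y_{M}^{e_{M}}$ with $e_{i}\in\{0,1\}$ would be distinct, as one sees from the last place where two exponent sequences differ. They would all lie in $B(R)$, against (\ref{eq:M}). So fewer than $M$ elements of $X$ generate $\langle X\rangle$. Adding their inverses and $e$ proves (a).

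For (b), let $N_{i}$ be generated by the elements $x[s,t]x^{-1}$ with $|x|_{\Sigma}\leq i$. For $i\leq M$ these elements lie in $B(R^{3/4})$. By the previous paragraph $N_{i}=N_{i+1}$ for some $i<M$. Then $N_{i}$ is normal in $\Delta$, and so it equals $[\Delta,\Delta]$. Now apply (a).
\end{proof}

\section{Proof of the almost fixed point theorem}

We first choose a time at which the entropy grows slowly. The sum of $H(n+1)-H(n)$ over the integers $n\in[R^{1/6},R^{1/5}]$ is at most $\log|B_{S}(R^{1/2})|\leq DL$. The sum of $1/n$ over the same range is at least $L/32$. So we may fix $n$ with
\begin{equation}\label{eq:time}
R^{1/6}\leq n\leq R^{1/5}\qquad\text{and}\qquad n\left(H(n+1)-H(n)\right)\leq32D.
\end{equation}

For an operator $X$ put $\mathcal{P}X=\sum_{s}\mu(s)\pi(s)X\pi(s)^{-1}$. Define $Tu=\sum_{s}\mu(s)(u,b_{0}(s))b_{0}(s)$ and consider the ergodic average
\[
T_{n}=\frac{1}{n}\sum_{j=0}^{n-1}\mathcal{P}^{j}T.
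\]
All the operators $\mathcal{P}^{j}T$ are positive, of finite rank and of trace at most $1$. Since martingale differences are orthogonal, for every vector $u$
\begin{equation}\label{eq:cov}
\E(Y_{n},u)^{2}=n(T_{n}u,u).
\end{equation}
In the Hilbert--Schmidt norm,
\[
\sum_{s}\mu(s)\left\Vert \pi(s)T_{n}\pi(s)^{-1}-T_{n}\right\Vert _{HS}^{2}=2\,\mathrm{tr}\left((T_{n}-\mathcal{P}T_{n})T_{n}\right)=\frac{2}{n}\,\mathrm{tr}\left((T-\mathcal{P}^{n}T)T_{n}\right)\leq\frac{2}{n}.
\]
So for each $s\in S$ we have in the operator norm
\begin{equation}\label{eq:eta}
\left\Vert \pi(s)T_{n}-T_{n}\pi(s)\right\Vert \leq\eta:=2LR^{-1/12}.
\end{equation}

Let $\lambda_{0}=1/(2000D)$. Counted with multiplicity, at most $4000D$ eigenvalues of $T_{n}$ are greater than or equal to $\lambda_{0}/2$. Hence $[\lambda_{0}/2,\lambda_{0}]$ contains an interval $(\lambda,\lambda+\gamma)$ without eigenvalues, with
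\[
\gamma\geq\frac{1}{4000D(4000D+1)}\geq\frac{1}{L}.
\]
Let $Q$ be the spectral projection of $T_{n}$ for the eigenvalues that are at least $\lambda+\gamma$, and let $Q^{\perp}=1-Q$. The rank of $Q$ is at most $4000D$.

To get the first inequality of the theorem, put $Z=Q^{\perp}\pi(s)Q$. By (\ref{eq:eta}) we have $\left\Vert ZT_{n}-T_{n}Z\right\Vert \leq\eta$. Now $T_{n}\geq\lambda+\gamma$ on the range of $Q$, and $0\leq T_{n}\leq\lambda$ on the range of $Q^{\perp}$. Therefore
\[
(\lambda+\gamma)\left\Vert Z\right\Vert \leq\left\Vert ZT_{n}\right\Vert \leq\lambda\left\Vert Z\right\Vert +\eta,
\]
that is, $\left\Vert Z\right\Vert \leq\eta/\gamma$. The same argument for $s^{-1}$, followed by taking adjoints, bounds $Q\pi(s)Q^{\perp}$. Thus
\[
\left\Vert \pi(s)Q-Q\pi(s)\right\Vert =\left\Vert Q^{\perp}\pi(s)Q-Q\pi(s)Q^{\perp}\right\Vert \leq\frac{2\eta}{\gamma}\leq4L^{2}R^{-1/12}\leq\epsilon.
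\]

For the second inequality, let $u$ be a unit vector in the range of $Q^{\perp}$, and put $f(g)=(b(g),u)$. Let $\theta=(n+1)\left\Vert \zeta\right\Vert \leq2LR^{-1/20}$. Since $b(tw_{n})=b(t)+\pi(t)b(w_{n})$, it follows from (\ref{eq:mart}) that for $t\in S$
\[
\left|f(tw_{n})-(b(t),u)-(Y_{n},\pi(t)^{-1}u)\right|\leq\theta.
\]
In particular $|\E f(tw_{n})-(b(t),u)|\leq\theta$. Also $|\E f(w_{n+1})|\leq\theta$, again by (\ref{eq:mart}). Using (\ref{eq:lip}), (\ref{eq:cov}), (\ref{eq:eta}) and $(T_{n}u,u)\leq\lambda_{0}$, we get
\[
\E f(tw_{n})^{2}\leq2(2L+\theta)^{2}+2n(\lambda_{0}+\eta)\leq3n\lambda_{0}.
\]
Averaging over $t$ gives the same bound for $\E f(w_{n+1})^{2}$. Lemma \ref{lem:entropy} now shows that for every $s\in S$
\[
|(b(s),u)|\leq\sqrt{12n\lambda_{0}\kappa_{n}(s)}+2\theta.
\]
The right hand side does not depend on $u$, so it bounds $\left\Vert Q^{\perp}b(s)\right\Vert $. By (\ref{eq:entropy}) and (\ref{eq:time}),
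\[
\left(\sum_{s}\mu(s)\left\Vert Q^{\perp}b(s)\right\Vert ^{2}\right)^{1/2}\leq\sqrt{384D\lambda_{0}}+2\theta=\sqrt{0.192}+2\theta\leq\frac{1}{2}.
\]
Since $\sum_{s}\mu(s)\left\Vert b(s)\right\Vert ^{2}=1$, this proves Theorem \ref{thm:fix}.

\medskip

By the triangle inequality, the first estimate of the theorem extends to all $g\in\Gamma$:
\begin{equation}\label{eq:comm}
\left\Vert \pi(g)Q-Q\pi(g)\right\Vert \leq\epsilon|g|_{S}.
\end{equation}
We also need to know that the orbit moves away in the directions of the almost invariant functionals.

\begin{lem}\label{lem:escape}
In the situation of Theorem \ref{thm:fix}, for every integer $m$ with $1\leq m\leq R^{1/100}$ there is $g\in B_{S}(m)$ such that $\left\Vert Qb(g)\right\Vert \geq\sqrt{m}/2$.
\end{lem}

\begin{proof}
For $w\in B_{S}(m)$, inequality (\ref{eq:comm}) gives
\[
\left(\sum_{s}\mu(s)\left\Vert Q\pi(w)b_{0}(s)\right\Vert ^{2}\right)^{1/2}\geq\frac{\sqrt{3}}{2}-\left\Vert \zeta\right\Vert -m\epsilon\geq\frac{4}{5}.
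\]
Since $QY_{j}$ is a martingale, $\E\left\Vert QY_{m}\right\Vert ^{2}\geq(4/5)^{2}m$. By (\ref{eq:mart}), some value of $w_{m}$ satisfies $\left\Vert Qb(w_{m})\right\Vert \geq\frac{4}{5}\sqrt{m}-m\left\Vert \zeta\right\Vert \geq\sqrt{m}/2$.
\end{proof}

\section{Subgroups with smaller balls}

We return to the group $G$ satisfying (\ref{eq:M}). Put
\[
p=41^{\lfloor4000D\rfloor^{2}},\qquad\ell=\lceil\log_{2}L\rceil+1,\qquad\Lambda=2pL^{2\ell},\qquad J=\lfloor500D\rfloor+1.
\]
Then $J\log(2\Lambda)$ is at most an absolute constant times $D^{3}+D(\log L)^{2}$. Since $L\geq CD^{3}$ with $C$ large,
\begin{equation}\label{eq:budget}
(2\Lambda)^{J}\leq R^{1/200}.
\end{equation}
This is the only place where the full strength of the assumption on $R$ is used.

\begin{prop}\label{prop:descent}
Let $\Gamma$ be an infinite subgroup of $G$ with a generating set $S\subseteq B(R^{1/4})$ of at most $L^{2}$ elements. Then there are subgroups
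\[
\Gamma\geq\Delta_{0}\geq\Delta_{1}\geq\cdots\geq\Delta_{\ell}
\]
such that $\Delta_{0}$ has finite index in $\Gamma$ and $\Delta_{i+1}=[\Delta_{i},\Delta_{i}]$. Each $\Delta_{i}$ has a generating set $\Sigma_{i}\subseteq B_{S}(\Lambda)$ of at most $L^{2}$ elements, and
\[
|B_{S}(2r)|\geq R^{1/500}\,|B_{\Sigma_{\ell}}(r/\Lambda)|\qquad\text{whenever }R^{1/200}\leq r\leq R^{1/100}.
\]
\end{prop}

\begin{proof}
Since $B_{S}(R^{1/2})\subseteq B(R)$, Lemma \ref{lem:exist} and Theorem \ref{thm:fix} apply to $\Gamma$. Let $\pi$, $b$ and $Q$ be as given there. For $g\in\Gamma$ put
\[
\alpha(g)=\left\Vert (\pi(g)-1)Q\right\Vert ,\qquad\beta(g)=Qb(g).
\]
Note that $\alpha(g^{-1})=\alpha(g)$. We claim that
\begin{align}
\alpha(xgx^{-1}) & \leq\alpha(g)+2\epsilon|x|_{S},\label{eq:conj}\\
\alpha([g,h]) & \leq2\alpha(g)\alpha(h)+2\epsilon(|g|_{S}+|h|_{S}),\label{eq:shrink}\\
\left\Vert \beta(gh)-\beta(g)-\beta(h)\right\Vert  & \leq2L\,\alpha(g)|h|_{S}.\label{eq:add}
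\end{align}
For (\ref{eq:conj}), write $\alpha(xgx^{-1})=\left\Vert (\pi(g)-1)\pi(x)^{-1}Q\right\Vert $ and use (\ref{eq:comm}). For (\ref{eq:shrink}), put $X=\pi(g)-1$ and $Y=\pi(h)-1$. Then $\alpha([g,h])=\left\Vert (XY-YX)Q\right\Vert $, and
\[
\left\Vert XYQ\right\Vert \leq\left\Vert XQYQ\right\Vert +\left\Vert XQ^{\perp}\pi(h)Q\right\Vert \leq\alpha(g)\alpha(h)+2\epsilon|h|_{S},
\]
with the corresponding bound for $YXQ$. The vector in (\ref{eq:add}) equals $Q(\pi(g)-1)b(h)$. Taking adjoints shows that $\left\Vert Q(\pi(g)-1)\right\Vert =\alpha(g)$, so (\ref{eq:add}) follows from (\ref{eq:lip}).

\emph{A subgroup of finite index.} Let $\Delta_{0}$ be generated by the elements $g\in B_{S}(2p)$ with $\alpha(g)\leq1/10$. Suppose that its index in $\Gamma$ exceeds $p$. As the graph of cosets is connected, there are $p+1$ distinct cosets $g_{i}\Delta_{0}$ with $g_{i}\in B_{S}(p)$. The operators $Q\pi(g_{i})Q$ lie in the unit ball of a normed space of dimension at most $\lfloor4000D\rfloor^{2}$. By comparison of volumes, two of them, with indices $i\neq j$, are within distance $1/20$ of each other. Then (\ref{eq:comm}) gives
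\[
\alpha(g_{i}^{-1}g_{j})=\left\Vert (\pi(g_{j})-\pi(g_{i}))Q\right\Vert \leq\frac{1}{20}+2p\epsilon\leq\frac{1}{10}.
\]
So $g_{i}^{-1}g_{j}\in\Delta_{0}$, a contradiction. Thus the index is finite. By Lemma \ref{lem:milnor}(a), $\Delta_{0}$ has a generating set $\Sigma_{0}\subseteq B_{S}(2p)$ of at most $L^{2}$ elements, on which $\alpha\leq1/10$.

\emph{Commutator subgroups.} For $i<\ell$ let $\Sigma_{i+1}$ be the generating set of $\Delta_{i+1}=[\Delta_{i},\Delta_{i}]$ obtained from $\Sigma_{i}$ by Lemma \ref{lem:milnor}(b). Its elements have $\Sigma_{i}$-length at most $2M+2\leq L^{2}$. By induction
\[
\Sigma_{i}\subseteq B_{S}(2pL^{2i})\subseteq B_{S}(\Lambda)\subseteq B(R^{1/2}),
\]
so the lemma does apply at each stage. The conjugating elements $x$ and the conjugates $xsx^{-1}$ that occur also lie in $B_{S}(\Lambda)$.

Let $a_{i}$ be the maximum of $\alpha$ on $\Sigma_{i}$. From (\ref{eq:conj}) and (\ref{eq:shrink}) we get $a_{i+1}\leq2a_{i}^{2}+6\Lambda\epsilon$, and hence
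\[
4a_{i+1}\leq\max\left\{ (4a_{i})^{2},\,48\Lambda\epsilon\right\} .
\]
Since $4a_{0}\leq1/2$ and $48\Lambda\epsilon<1$, it follows that $4a_{i}\leq\max\{2^{-2^{i}},48\Lambda\epsilon\}$. For $i=\ell-1$ we have $2^{-2^{i}}\leq2^{-L}\leq\epsilon$, so $a_{\ell-1}\leq12\Lambda\epsilon$. Writing $x[s,t]x^{-1}=[xsx^{-1},xtx^{-1}]$ and using (\ref{eq:conj}) once more, we conclude that every element of $\Sigma_{\ell}$ is a commutator of two elements of
\[
W=\{g\in B_{S}(\Lambda):\alpha(g)\leq14\Lambda\epsilon\}.
\]

\emph{The ball of $\Delta_{\ell}$ is small for $\beta$.} Let $r$ be as in the statement and let $y\in B_{\Sigma_{\ell}}(r/\Lambda)$. Then $y\in B_{S}(r)$. Moreover $y=g_{1}\cdots g_{k}$ with $g_{i}\in W$ and $k\leq4r/\Lambda$, where the factors can be matched into pairs of mutually inverse elements. Applying (\ref{eq:add}) at most $k$ times gives
\[
\Bigl\Vert\beta(y)-\sum_{i}\beta(g_{i})\Bigr\Vert\leq28L\Lambda^{2}\epsilon k^{2}.
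\]
For $g\in W$, inequality (\ref{eq:add}) with $h=g^{-1}$ gives $\left\Vert \beta(g)+\beta(g^{-1})\right\Vert \leq28L\Lambda^{2}\epsilon$. Altogether
\[
\left\Vert \beta(y)\right\Vert \leq42L\Lambda^{2}\epsilon k^{2}\leq672L\epsilon r^{2}\leq\frac{1}{2}.
\]
Together with (\ref{eq:lip}) and (\ref{eq:comm}), this shows that for every $g\in B_{S}(r)$
\begin{equation}\label{eq:near}
\left\Vert \beta(gy)-\beta(g)\right\Vert =\left\Vert Q\pi(g)b(y)\right\Vert \leq\left\Vert \beta(y)\right\Vert +2L\epsilon r^{2}\leq1.
\end{equation}

\emph{Disjoint translates.} Let $m=\lfloor r\rfloor$, and take a word of length at most $m$ representing the element given by Lemma \ref{lem:escape}. From one prefix of this word to the next, $\beta$ changes by at most $2L$. So for each integer $i$ with $0\leq5Li\leq\sqrt{m}/2$ there is a prefix $z_{i}$ with
\[
5Li\leq\left\Vert \beta(z_{i})\right\Vert \leq5Li+2L.
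\]
There are at least $\sqrt{m}/(10L)\geq R^{1/500}$ such integers. By (\ref{eq:near}) the sets $z_{i}B_{\Sigma_{\ell}}(r/\Lambda)$ are pairwise disjoint, and they are all contained in $B_{S}(2r)$.
\end{proof}

The hypothesis of the proposition is inherited from the one ball $B(R)$ of the ambient group, so it can be applied again and again with the same $R$.

\begin{prop}\label{prop:chain}
There are subgroups $G=G_{0}\geq G_{1}\geq\cdots\geq G_{q}$ such that $G_{q}$ is finite, each $G_{i}$ has a generating set contained in $B(R^{1/200})$, and each $G_{i+1}$ either has finite index in $G_{i}$ or equals $[G_{i},G_{i}]$. In particular $G$ is virtually polycyclic. Its Hirsch length is at most $2D$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:milnor}(a), $\Gamma_{0}=G$ has a generating set $S_{0}\subseteq B(1)$ of at most $L^{2}$ elements. As long as $j<J$ and $\Gamma_{j}$ is infinite, apply Proposition \ref{prop:descent} to $\Gamma_{j}$ and $S_{j}$, and let $\Gamma_{j+1}=\Delta_{\ell}$ and $S_{j+1}=\Sigma_{\ell}$. This is permitted, because $S_{j}\subseteq B(\Lambda^{j})$ and $\Lambda^{J}\leq R^{1/200}$ by (\ref{eq:budget}).

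Suppose that $\Gamma_{0},\ldots,\Gamma_{J-1}$ are all infinite, and put $r_{j}=R^{1/100}(2\Lambda)^{-j}$. For $j<J$ the number $r=r_{j}/2$ lies between $R^{1/200}$ and $R^{1/100}$, by (\ref{eq:budget}). Hence
\[
|B_{S_{j}}(r_{j})|\geq R^{1/500}\,|B_{S_{j+1}}(r_{j+1})|.
\]
Multiplying these inequalities gives $|B(R)|\geq R^{J/500}>R^{D}$, a contradiction. So the process reaches a finite group, and the subgroups met on the way form the required chain. Virtually polycyclic groups are closed under extensions and under passing to overgroups of finite index, see \cite{Se83}. Thus $G$ is virtually polycyclic.

The Hirsch length $h$ of $G$ is the sum of the ranks of $G_{i}/G_{i+1}$ over the commutator steps. For each such step, choose among the generators of $G_{i}$ a basis of $(G_{i}/G_{i+1})\otimes\mathbb{Q}$. List the chosen elements as $t_{1},\ldots,t_{h}$, in order of increasing $i$. The products $t_{1}^{m_{1}}\cdots t_{h}^{m_{h}}$ with integer exponents are distinct: cancel the initial steps in which two exponent sequences agree, and pass to the next quotient $G_{i}/G_{i+1}$. If $h>2D$, we use only the first $\lfloor2D\rfloor+1$ elements, with exponents between $0$ and $R^{1/2}$. This gives more than $R^{D}$ elements of $B(R)$, which is impossible.
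\end{proof}

\section{Application to the growth of groups}

By Wolf's theorem \cite{Wo68}, a virtually polycyclic group that is not virtually nilpotent has exponential growth. It remains to show that this growth would already be visible at radius $R$.

Let $N$ be a finitely generated virtually nilpotent group. It has a characteristic subgroup $N_{0}$ of finite index that is nilpotent and torsion-free \cite{Se83}. Let $A\cong\mathbb{Z}^{k}$ be the abelianization of $N_{0}$ modulo torsion. Then $k$ is at most the Hirsch length of $N$, and $k\geq1$ if $N$ is infinite. Every automorphism of $N$ acts on $A$. Let $K$ be the kernel of the conjugation action of $N$ on $A$, which is a characteristic subgroup containing $N_{0}$.

\begin{lem}\label{lem:transfer}
The index of $K$ in $N$ is at most $3^{k^{2}}$. There is a homomorphism $\varphi:K\rightarrow A$ whose image has finite index and which commutes with all automorphisms of $N$.
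\end{lem}

\begin{proof}
The group $N/K$ is a finite subgroup of $\mathrm{GL}_{k}(\mathbb{Z})$, so by Minkowski's lemma it embeds in $\mathrm{GL}_{k}(\mathbb{Z}/3\mathbb{Z})$. Write $A=N_{0}/N_{1}$. Then $A$ is a central subgroup of $K/N_{1}$ of some finite index $m$. The transfer to a central subgroup is the $m$th power map, so $\varphi(x)=x^{m}N_{1}$ is a homomorphism to $A$. It is equivariant, and its image contains $mA$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Suppose that $G$ satisfies (\ref{eq:M}) and is not virtually nilpotent. Let $\Delta$ be the last group in the chain of Proposition \ref{prop:chain} that is not virtually nilpotent. The next group $N$ is virtually nilpotent. It therefore has infinite index in $\Delta$, and so $N=[\Delta,\Delta]$. Both groups have generating sets contained in $B(R^{1/200})$. Let $N_{0}$, $A$, $K$ and $\varphi$ be as above, and note that $k\leq2D$. The group $\Delta$ acts on $A$ by conjugation.

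We claim that one of the generators of $\Delta$ has spectral radius greater than $1$ on $A$. Suppose not. By Kronecker's theorem all eigenvalues of the generators are then roots of unity. The image $\overline{\Delta}$ of $\Delta$ in $\mathrm{GL}(A)$ is finitely generated and has finite commutator subgroup $N/K$, so its center has finite index. Hence each generator has a positive power that is central and unipotent in $\overline{\Delta}$. These powers generate a central subgroup $U$, which is unitriangular in a suitable rational basis. The quotient $\overline{\Delta}/U$ has finite commutator subgroup and finite abelianization, so it is finite.

Let $\Delta'$ be the subgroup of finite index in $\Delta$ consisting of the elements that map into $U$ and act trivially on $N/N_{0}$. After tensoring with $\mathbb{Q}$, the factors of the lower central series of $N_{0}$ are quotients of tensor powers of $A\otimes\mathbb{Q}$. So $\Delta'$ acts unitriangularly on them. As $N_{0}$ is torsion-free, the isolators of the terms of this series form a series ending in the trivial group, with torsion-free factors. Refining it, we obtain a finite $\Delta'$-invariant series of $N_{0}$ on whose factors $\Delta'$ acts trivially. Since $\Delta'$ also acts trivially on $N/N_{0}$ and on $\Delta/N$, it is nilpotent. This contradicts the choice of $\Delta$ and proves the claim.

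So let $t$ be a generator with spectral radius $\rho>1$. A monic integer polynomial of degree $k$ with all roots of modulus at most $2$ has coefficients bounded by $3^{k}$, so there are at most $9^{k^{2}}$ such polynomials. The positive powers of $t$ have distinct spectral radii, and hence distinct characteristic polynomials. Thus $\rho^{j}>2$ for some positive integer $j\leq9^{k^{2}}+1$. Choose a nonzero homomorphism $f:A\rightarrow\mathbb{C}$ and a complex number $z$ with $|z|=\rho^{j}$ such that $f(t^{j}\cdot a)=zf(a)$ for all $a\in A$.

By Schreier's lemma, $K$ is generated by elements of $B(2\cdot3^{k^{2}}R^{1/200})$. One of them, say $u$, has $f(\varphi(u))\neq0$. Consider the products
\[
\prod_{i=0}^{M-1}\left(t^{ij}ut^{-ij}\right)^{e_{i}},\qquad e_{i}\in\{0,1\}.
\]
They belong to $K$, and their images under $f\circ\varphi$ are the numbers $f(\varphi(u))\sum_{i}e_{i}z^{i}$. These are distinct because $|z|>2$. Each product has length at most
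\[
M\left(2jM+2\cdot3^{k^{2}}\right)R^{1/200}\leq R.
\]
So $|B(R)|\geq2^{M}$, against (\ref{eq:M}). This proves the first assertion.

For the second, let $G$ be a group that is not virtually nilpotent, let $r\geq1$, and put $D=(\log r/C)^{1/3}$. If $D\geq1$, the first assertion gives $|B_{S}(r)|>r^{D}$. If $D<1$, the same holds because $G$ is infinite and so $|B_{S}(r)|>r$. Finally $r^{D}=\exp(c(\log r)^{4/3})$.
\end{proof}

\section{The corollaries and a remark}

\begin{proof}[Proof of Corollary \ref{cor:hom}]
By Theorem \ref{thm:gap} and Proposition \ref{prop:chain}, $G$ is virtually nilpotent of Hirsch length at most $2D$. Apply Lemma \ref{lem:transfer} with $N=G$. Then $1\leq k\leq2D$, the subgroup $K$ has index at most $3^{4D^{2}}$, and $\varphi(K)$ is a nontrivial free abelian group.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:walk}]
Use the notation from the proof of Lemma \ref{lem:exist}, with $\Gamma=G$, and put $u_{j}=\left\Vert \xi_{j}\right\Vert ^{2}=\mu^{*2j}(e)$. Then $0\leq a_{j}\leq u_{j}-u_{j+1}$. For $g\in B_{S}(r)$ we have $\left\Vert \pi(g)\xi_{j}-\xi_{j}\right\Vert ^{2}\leq4|S|r^{2}a_{j}$. The average of $\pi(g)\xi_{j}$ over $B_{S}(r)$ has squared norm at most $1/|B_{S}(r)|$, since $\xi_{j}$ is a probability vector. Hence
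\[
u_{j}\leq\frac{2}{|B_{S}(r)|}+8|S|r^{2}(u_{j}-u_{j+1}).
\]
As long as $u_{j}\geq4/|B_{S}(r)|$, this gives $u_{j+1}\leq(1-1/(16|S|r^{2}))u_{j}$. Therefore
\[
u_{n}\leq\frac{4}{|B_{S}(r)|}+\exp\left(-\frac{n}{16|S|r^{2}}\right).
\]
Take $r=n^{1/4}$, apply Theorem \ref{thm:gap}, and note that $4^{4/3}<7$.
\end{proof}

The exponent $4/3$ comes from (\ref{eq:budget}). There are about $D$ steps, and in each of them the box principle multiplies the lengths of the generators by $\exp(O(D^{2}))$. The bounds in Theorem \ref{thm:fix} are polynomial in $D$. So in this approach, what stands between Theorem \ref{thm:gap} and a lower bound of the form $\exp(n^{c})$ is the passage from almost invariant functionals to subgroups. We have not been able to carry out that passage at polynomial cost, and the present results do not settle the gap conjecture even in this weak form.

\begin{thebibliography}{BDKY15}

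\bibitem[BDKY15]{BDKY15}Benjamini, I.; Duminil-Copin, H.; Kozma, G.; Yadin, A. Disorder, entropy and harmonic functions. Ann. Probab. 43 (2015), 2332--2373.

\bibitem[CS93]{CS93}Coulhon, T.; Saloff-Coste, L. Isop\'erim\'etrie pour les groupes et les vari\'et\'es. Rev. Mat. Iberoamericana 9 (1993), 293--314.

\bibitem[EK10]{EK10}Erschler, A.; Karlsson, A. Homomorphisms to $\mathbb{R}$ constructed from random walks. Ann. Inst. Fourier (Grenoble) 60 (2010), 2095--2113.

\bibitem[EO18]{EO18}Erschler, A.; Ozawa, N. Finite-dimensional representations constructed from random walks. Comment. Math. Helv. 93 (2018), 555--586.

\bibitem[Gri84]{Gri84}Grigorchuk, R. I. Degrees of growth of finitely generated groups and the theory of invariant means. Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984), 939--985.

\bibitem[Gri89]{Gri89}Grigorchuk, R. I. On the Hilbert--Poincar\'e series of graded algebras associated with groups. Mat. Sb. 180 (1989), 207--225.

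\bibitem[Gri14]{Gri14}Grigorchuk, R. On the gap conjecture concerning group growth. Bull. Math. Sci. 4 (2014), 113--128.

\bibitem[Gr81]{Gr81}Gromov, M. Groups of polynomial growth and expanding maps. Inst. Hautes \'Etudes Sci. Publ. Math. 53 (1981), 53--78.

\bibitem[K08]{K08}Karlsson, A. Ergodic theorems for noncommuting random products. Lecture notes, 2008.

\bibitem[K24]{K24}Karlsson, A. A metric fixed point theorem and some of its applications. Geom. Funct. Anal. 34 (2024); arXiv:2207.00963.

\bibitem[Kl10]{Kl10}Kleiner, B. A new proof of Gromov's theorem on groups of polynomial growth. J. Amer. Math. Soc. 23 (2010), 815--829.

\bibitem[KS97]{KS97}Korevaar, N. J.; Schoen, R. M. Global existence theorems for harmonic maps to non-locally compact spaces. Comm. Anal. Geom. 5 (1997), 333--387.

\bibitem[LP13]{LP13}Lee, J. R.; Peres, Y. Harmonic maps on amenable graphs and a diffusive lower bound for random walks. Ann. Probab. 41 (2013), 3392--3419.

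\bibitem[LM91]{LM91}Lubotzky, A.; Mann, A. On groups of polynomial subgroup growth. Invent. Math. 104 (1991), 521--533.

\bibitem[Mi68]{Mi68}Milnor, J. Growth of finitely generated solvable groups. J. Differential Geometry 2 (1968), 447--449.

\bibitem[Mo95]{Mo95}Mok, N. Harmonic forms with values in locally constant Hilbert bundles. J. Fourier Anal. Appl., Special Issue (1995), 433--453.

\bibitem[Oz18]{Oz18}Ozawa, N. A functional analysis proof of Gromov's polynomial growth theorem. Ann. Sci. \'Ec. Norm. Sup\'er. (4) 51 (2018), 549--556.

\bibitem[Se83]{Se83}Segal, D. Polycyclic groups. Cambridge Tracts in Mathematics, 82. Cambridge University Press, Cambridge, 1983.

\bibitem[ST10]{ST10}Shalom, Y.; Tao, T. A finitary version of Gromov's polynomial growth theorem. Geom. Funct. Anal. 20 (2010), 1502--1547.

\bibitem[TY16]{TY16}Tointon, M.; Yadin, A. Horofunctions on graphs of linear growth. C. R. Math. Acad. Sci. Paris 354 (2016), 1151--1154.

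\bibitem[Wi11]{Wi11}Wilson, J. S. The gap in the growth of residually soluble groups. Bull. Lond. Math. Soc. 43 (2011), 576--582.

\bibitem[Wo68]{Wo68}Wolf, J. A. Growth of finitely generated solvable groups and curvature of Riemannian manifolds. J. Differential Geometry 2 (1968), 421--446.

\end{thebibliography}
\end{document}
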